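\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Hy}{\mathbb H}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fe}{\mathfrak e}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\spt}{supp}
\DeclareMathOperator{\dist}{dist}

\title[Poincar\'e--Einstein fillings in all dimensions]{Poincar\'e--Einstein Fillings for Almost Maximal Yamabe Constant in All Dimensions}
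\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a closed conformal manifold of dimension $n\ge3$ is the conformal infinity of a Poincar\'e--Einstein manifold whenever its Yamabe constant is close enough to that of the round sphere. The threshold depends only on $n$. Nothing is assumed about curvature, fundamental group or spin structures. The filling is constructed as a space of almost round metrics in the conformal class. Its completeness comes from singular dimension descent, and an averaged decay estimate allows its natural metric to be corrected to an Einstein metric.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Yamabe constant of a closed connected Riemannian manifold $(M^n,g)$, $n\ge3$, is
$$
Y(M,[g])=\inf_{\tilde g\in[g]}\vol(M,\tilde g)^{\frac{2-n}n}\int_MR_{\tilde g}\,dv_{\tilde g}.
$$
By Aubin \cite{Aub76}, it is at most the value $Y_n$ of the round sphere. The minimal hypersurface method gives obstructions to its positivity. Bi--Zhu \cite{BZ26} carried this method through singular hypersurfaces, and Jia \cite{Jia26} used their descent to show that $Y\le0$ on Schoen--Yau--Schick manifolds of every dimension. We apply the descent at the other end of the range, where $Y$ is close to $Y_n$, and obtain an existence theorem.

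Let $\overline X$ be a compact $(n+1)$-manifold with interior $X$, boundary $M$ and boundary defining function $r$. A metric $g_+$ on $X$ is a \emph{Poincar\'e--Einstein filling} of $(M,[g])$ if $\Ric_{g_+}=-ng_+$ and $r^2g_+$ extends to a $C^2$ metric on $\overline X$ which induces $[g]$. A central problem of conformal geometry is to decide which conformal manifolds have a filling.

Graham--Lee \cite{GL91} filled the classes that are $C^{2,\alpha}$-close to the round one. Biquard \cite{Biq00} and Lee \cite{Lee06} perturbed other nondegenerate fillings. For $n=3$ there are recent global results. Mazurowski--Wang--Yao--Zhou \cite{MWYZ26} construct equivariant fillings of Yamabe-positive classes on $S^3$; see also Loren \cite{Lor26}. In higher dimensions positivity is not enough. The manifold $\mathbb{CP}^2$ does not bound, and Gursky--Han \cite{GH17} found Yamabe-positive classes on $S^7$ with no filling on the ball.

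When $Y$ is close to $Y_n$, Li--Qing--Shi \cite{LQS17} showed that a filling, if there is one, has curvature close to $-1$. The same hypothesis appears in the compactness theorem of Chang--Ge--Qing \cite{CGQ20}. We show that it produces the filling, including the manifold $X$.

\begin{theorem}\label{thm:main}
For every $n\ge3$ there are $\delta_n,C_n>0$ with the following property. Let $(M^n,g)$ be closed and connected, with
$$
Y(M,[g])\ge Y_n-\delta,\qquad 0<\delta\le\delta_n.
$$
Then $(M,[g])$ has a Poincar\'e--Einstein filling $(X,g_+)$. Its sectional curvature satisfies $|\sec+1|\le C_n\delta^{1/(8n)}$, and $\overline X$ is built from handles of index at most $n/2$.
\end{theorem}

The hypothesis does not confine $(M,[g])$ to a neighborhood of a model. It holds on infinitely many manifolds in each dimension; see Appendix \ref{app:examples}. Our constant $\delta_n$ is not explicit.

The filling restricts the topology of $M$ in the way that Schoen--Yau \cite{SY88} found for conformally flat manifolds of positive scalar curvature.

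\begin{corollary}\label{cor:top}
In the situation of Theorem \ref{thm:main}, $M$ bounds a compact aspherical manifold, $\pi_1(M)$ is torsion-free and word-hyperbolic, and $\pi_i(M)=0$ for $2\le i<n/2$. The universal cover of $M$ is diffeomorphic to an open subset of $S^n$.
\end{corollary}

\begin{proof}[Proof of Corollary \ref{cor:top} from Theorem \ref{thm:main}]
For small $r_0$, the domain $K=\{r\ge r_0\}\cong\overline X$ has strictly convex boundary. Its lift $\widetilde K$ is therefore a convex subset of the Hadamard manifold $\widetilde X$. So $K$ is aspherical and $\pi_1(K)$ is torsion-free and word-hyperbolic. Dually, $K$ is built from $M$ by handles of index at least $n/2+1$, so $\pi_i(M)=\pi_i(K)$ for $i<n/2$. In particular $\partial\widetilde K$ is the universal cover of $M$. Radial projection from an interior point embeds it in $S^n$.
\end{proof}

Hyperbolic space is the set of round metrics in the conformal class of $S^n$. We imitate this description. The \emph{defect} $\fd$ of a metric measures its $H^1$-distance from the round sphere after a set of small capacity is discarded (Definition \ref{def:chart}). A metric is \emph{balanced} if it solves the Yamabe equation modulo $n+1$ eigenfunctions (Definition \ref{def:balanced}). The main estimate says that a small defect is automatically much smaller.

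\begin{theorem}\label{thm:defect}
There are $\eps_0,C>0$, depending only on $n$, with the following property. If $M$ is closed, connected and oriented, $g$ is balanced, $\fd(g)\le\eps_0$ and $Y(M,[g])\ge Y_n-\delta$, then $\fd(g)^2\le C\delta$.
\end{theorem}

This estimate rests on an inequality of Callias type, which we derive from the cube inequality of Bi--Zhu. We apply it on the cone over $M$ and average over its center. The result is an integrated version of Llarull's inequality (compare \cite{WWXZ26}) with a Hessian remainder.

Theorem \ref{thm:defect} implies that the balanced metrics of small defect form a \emph{complete}, almost hyperbolic manifold. The metrics concentrated near points of $M$ form a collar of it. The linearized Einstein operator is not invertible on bounded tensors, so pinching alone does not let us solve the Einstein equation. We show that the defect decays exponentially on average over geodesic spheres, and invert the operator with a power of the defect as weight.

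Several ideas are borrowed. A moduli space with $M$ at its end is the device of Donaldson \cite{Don83}, and our metric on it is the information metric used by Hitchin \cite{Hit90}. Stretching along graphs goes back to the Jang equation \cite{SY81}; weighted and iterated forms are used in \cite{OAI26,Bi26}. Sets of small size are discarded in the three-dimensional stability theorems of Dong--Song \cite{DS25} and Mazurowski--Yao \cite{MY24}. Almost Einstein metrics are corrected under weighted integral conditions in \cite{HJ22}.

\section{Preliminaries}

Let $g_0$ be the unit round metric on $S^n$ and $\omega$ its volume. Put
$$
N=n+1,\qquad\kappa=n(n-1),\qquad q=\frac{n+2}{n-2},\qquad p=\frac{2n}{n-2},
$$
so that $Y_n=\kappa\omega^{2/n}$. Fix a smooth $\beta:[0,\infty)\to[0,1]$ with $\beta=1$ on $[0,\frac18]$ and $\beta=0$ on $[\frac14,\infty)$. An unmarked norm $\|\cdot\|$ is an $L^2$ norm. When working with sequences we omit the index and pass freely to subsequences.

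\subsection{Weighted scalar curvature and stretching}
For a smooth positive density $\mu=e^{-f}dv_g$, let $\Div_\mu$ be its divergence operator and
$$
\cS(g,\mu)=R_g+2\Delta f-|df|^2.
$$
Thus $\cS(g,\psi^2dv_g)=R_g-4\Delta\psi/\psi$. Dimension descent enters only through the next statement.

\begin{theorem}[Cube inequality]\label{thm:cube}
Let $(Z^N,g)$ be compact and oriented. Let $(Z,\partial Z)\to([-1,1]^N,\partial[-1,1]^N)$ be a smooth map of nonzero degree for which the preimages of opposite faces are at distance at least $D$. Then $\min_Z\cS(g,\mu)\le C_ND^{-2}$ for every $\mu$.
\end{theorem}

This is \cite[Theorem B]{BZ26} with base a point and an admissible parameter $\lambda\le0$. For such $\lambda$ the weighted curvature used there is at least $\cS$.

For a function $u$ write $W=(1+|du|^2)^{1/2}$.

\begin{lemma}[Stretching]\label{lem:stretch}
Let $0<t\le1$ and $V=t\nabla u/W$, and define $g'$ by $g'^{-1}=g^{-1}-V\otimes V$. Then
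$$
\cS(g',\mu)\ge\cS(g,\mu)+P(V)+\tfrac12t^2W^{-6}|\nabla^2u|^2,\qquad P(V):=(\Div_\mu V)^2+2V(\Div_\mu V).
$$
For $t=1$ one has $g'=g+du^2$.
\end{lemma}
\begin{proof}
The assertion is trivial in the interior of $\{du=0\}$, so by continuity assume $s=|du|>0$. Let $\nu$ and $A$ be the unit normal and second fundamental form of the level sets $\Sigma$. The Gauss equation and the variation formula for mean curvature give
$$
\cS(g,\mu)=\cS(g|_\Sigma,\mu/du)-|\nabla^\Sigma\log s|^2-|A|^2-P(\nu).
$$
Write $V=\sin\theta\,\nu$. Passing to $g'$ leaves the first term unchanged and multiplies $s$, $A$ and $\nu$ by $\cos\theta$. Direct expansion gives $P(\cos\theta\,\nu)+P(\sin\theta\,\nu)=P(\nu)-(\nu\theta)^2$. Hence
$$
\cS(g',\mu)-\cS(g,\mu)-P(V)=(2\alpha-\alpha^2)|\nabla^\Sigma\log s|^2+\sin^2\theta\,|A|^2+(\nu\theta)^2,
$$
where
$$
\alpha=-\frac{d\log\cos\theta}{d\log s}=\frac{t^2s^2}{W^2(1+(1-t^2)s^2)}\in[t^2s^2W^{-4},1).
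$$
Since $d\theta/ds\ge tW^{-3}$, the three terms bound the mixed, tangential and normal parts of $\nabla^2u$ as claimed.
\end{proof}

\begin{lemma}\label{lem:exist}
On a closed manifold, for $\lambda>0$ and smooth $H$, the equation $\Div_\mu(\nabla u/W)=\lambda u-H$ has a smooth solution, and $|\lambda u|\le\sup|H|$.
\end{lemma}
\begin{proof}
The bound on $u$ is the maximum principle. At a maximum of $|du|$ we have $\nabla^2u(\nabla u,\cdot)=0$. Differentiating the equation along $\nabla u$ there gives
$$
\lambda|du|^2\le|dH||du|-W^{-1}(\Ric+\nabla^2f)(\nabla u,\nabla u).
$$
This bounds $|du|$. The equation is then uniformly elliptic, and the continuity method applies with $H$ replaced by $tH$.
\end{proof}

\subsection{An inequality of Callias type}
Let $|df|_{\tr}$ be the sum of the singular values of $df$. On spin manifolds, inequalities like the following come from Callias operators; compare \cite{CZ24}.

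\begin{proposition}\label{prop:callias}
There is $c_N>0$ with the following property. Let $(Z^N,g)$ be closed and oriented, and let $f:Z\setminus\{z_*\}\to\R^N$ be smooth and proper, of nonzero degree. Let $\Pi\le|f|^2-2|df|_{\tr}$ be continuous. Assume that
$$
|df|\le c_N|f|^2,\qquad\Pi\le\tfrac12|f|^2\qquad\text{near }z_*.
$$
Then there is a compact $K\subset Z\setminus\{z_*\}$ such that $\min_K(\cS(g,\mu)+\Pi)\le0$ for every smooth positive density $\mu$ on $Z$.
\end{proposition}
\begin{proof}
Choose $L\ge10$ so that the conditions near $z_*$ hold where $|f|_\infty:=\max_i|f_i|\ge L$. Put $K=\{|f|_\infty\le2L\}$, and suppose that $\cS+\Pi\ge2c>0$ on $K$.

Fix an odd increasing diffeomorphism $\sigma:(-2,2)\to\R$ with $\sigma(t)=t$ on $[0,1]$, $\sigma(t)\ge t$ on $[1,2)$ and $\sigma(t)=(2-t)^{-1}$ near $2$. Extend it by $\pm\infty$, and put $H_i=L\sigma(f_i/L)$.

Fix $\lambda>0$. We define metrics $g^{(0)}=g,\dots,g^{(N)}$ inductively. Given $g^{(i-1)}$, take $\Lambda$ large. On $\{|f|_\infty\le3L\}$, compose $H_i$ with a smooth odd nondecreasing function which is the identity on $[0,\Lambda]$ and constant on $[2\Lambda,\infty]$. Extend the result to a smooth function $H_i^\Lambda$ on $Z$. In the metric $g^{(i-1)}$, solve
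$$
\Div_\mu V_i=v_i-H_i^\Lambda,\qquad V_i=\nabla u_i/W_i,\qquad v_i=\lambda u_i,
$$
and set $g^{(i)}=g^{(i-1)}+du_i^2$.

We claim that, for large $\Lambda$,
\begin{equation}\label{eq:barrier}
\pm v_i>1\quad\text{on }K\cap\{\pm H_i\ge\Lambda\}.
\end{equation}
Take the upper sign and a point $x$ of this set. Let $B$ be the $g^{(i-1)}$-ball about $x$ of radius $\rho=8N/\Lambda$. On $B$ the function $(2L-f_i)/L^2$ has gradient at most $9Nc_N$, because $g^{(i-1)}\ge g$. So $H_i^\Lambda\ge\Lambda/2$ on $B$ if $c_N$ is small. The hemisphere $\phi=(\rho^2-\dist(x,\cdot)^2)^{1/2}$ satisfies $\Div_\mu(\nabla\phi/W)\ge-2N/\rho=-\Lambda/4$ once $\Lambda$ is large. It is vertical at $\partial B$, so $u_i-\phi$ attains its minimum at an interior point $x'$. The equation gives $v_i(x')\ge\Lambda/4$, and $u_i(x)\ge u_i(x')$. This proves \eqref{eq:barrier}.

Thus $|v|>1$ on $\partial K$, and the linear homotopy from $f$ to $v=(v_i)$ has no zero there. So $v|_K$ has nonzero degree over the unit ball. On $K\cap\{|v|\le1\}$ the truncations are inactive. We have $V_i(v_i)\ge0$, and $\sum V_i\otimes V_i\le g^{-1}$ implies $\sum V_i(H_i)\le|dH|_{\tr}$. By Lemma \ref{lem:stretch}, on this set
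$$
\cS(g^{(N)},\mu)\ge\cS(g,\mu)+|H-v|^2-2|dH|_{\tr}.
$$
Where $|f|_\infty\le L$ we have $H=f$. Elsewhere $|dH|_{\tr}\le Cc_N|H|^2$, so the last two terms add up to at least $\frac12|f|^2\ge\Pi$. Hence there is $\eta_0\in(0,1)$, independent of $\lambda$, with $\cS(g^{(N)},\mu)\ge c$ on $K\cap\{|v|\le\eta_0\}$.

Choose a regular value $\eta\in[\eta_0/2,\eta_0]$ of $|v|$. Truncating the functions $\sqrt Nv_i/\eta$ smoothly at $\pm1$ maps $K\cap\{|v|\le\eta\}$ to the cube with nonzero degree. Since $|du_i|_{g^{(N)}}\le1$, the preimages of opposite faces are at distance at least $\eta_0/(\lambda\sqrt N)$. For small $\lambda$ this contradicts Theorem \ref{thm:cube}.
\end{proof}

\section{The chart framework}

Until the last paragraph of Section \ref{sec:einstein}, $M$ is closed, connected and oriented.

\subsection{Charts and the defect}
\begin{definition}[Charts]\label{def:chart}
A \emph{chart} of $(M,g)$ consists of an open set $U\subset M$, a smooth open embedding $U\to S^n$ with $|g-g_0|_{g_0}\le\frac12$ on $U$, and a function $\chi\in C_c^\infty(U;[0,1])$. We regard $U$ as a subset of both manifolds and extend $\chi$ by zero to both. With $\nabla$ the round connection, set
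$$
\fe(g)^2=\inf\Big\{\int_U\chi^2\big(|g-g_0|^2+|\nabla g|^2\big)+\|1-\chi\|^2_{H^1(M)}+\|1-\chi\|^2_{L^2(S^n)}\Big\},
$$
where the infimum is over all charts. The \emph{defect} of $g$ is $\fd(g)=\fe(g)+\|R_g-\kappa\|_{L^n}$.
\end{definition}

Lipschitz cutoffs give the same infimum. If $Y(M,[g])\ge Y_n/2$ and $\fd(g)$ is small, then $\vol(M)$ is close to $\omega$, and the definition of $Y$ gives
\begin{equation}\label{eq:sob}
\|\psi\|_{L^p(M)}\le C\|\psi\|_{H^1(M)}.
\end{equation}

\begin{definition}[Good charts]
Write $\Omega=\{\chi=1\}$. A chart is \emph{good at scale $\eps$} if the following hold, with a constant $C$ that stays bounded along any sequence under consideration.
\begin{enumerate}[label=\textup{(G\arabic*)}]
\item\label{G1} On $\spt\chi$ one has $g=g_0+k$, where $k$ is a smooth tensor on $S^n$ with $|k|\le\frac14$, and $\|k\|_{H^1}+\|d\chi\|\le C\eps$.
\item\label{G2} Both $M\setminus\Omega$ and $S^n\setminus\Omega$ have volume at most $C\eps^p$.
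\item\label{G3} For all $\psi\in H^1(M)$, $\int_{\spt\chi}(|\nabla k|^2+|d\chi|^2)\psi^2\le C\|\psi\|^2_{H^1(M)}$.
\item\label{G4} Outside a set of measure $C\eps$, every $x_*\in S^n$ is interior to $\Omega$ and satisfies $\int_{S^n\setminus\Omega}|x-x_*|^{-n}dx\le\eps$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:good}
If \eqref{eq:sob} holds and $\fe(g)\le\eps$, with $\eps>0$ small, then there is a good chart at scale $\eps$ with $|k|\le\frac1{20}$.
\end{lemma}
\begin{proof}
Take a nearly optimal chart with cutoff $\chi_0$. Multiplying $\chi_0$ by $\beta(100|g-g_0|^2)$ costs a constant factor and gives $|g-g_0|\le\frac1{20}$ on its support. On $M$ solve
$$
(1-\Delta)\phi=e:=\chi_0^2(|g-g_0|^2+|\nabla g|^2)+|d\chi_0|^2.
$$
Then $\phi\ge0$. Testing with $1-\exp(-\phi)$ and with $\exp(-\phi)\psi^2$ gives
$$
\|1-\exp(-\phi)\|_{H^1}\le C\eps,\qquad\int\exp(-\phi)(e+|d\phi|^2)\psi^2\le C\|\psi\|_{H^1}^2.
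$$
So $\xi=1-\chi_0\exp(-\phi)$ has $H^1$ norm at most $C\eps$ on both $M$ and $S^n$. Put
\begin{equation}\label{eq:recipe}
\chi=\beta(\xi),\qquad k=\beta(\xi/2)(g-g_0).
\end{equation}
Then \ref{G1} and \ref{G3} hold, and the two Sobolev inequalities give \ref{G2}. If $\xi(x_*)<\frac1{16}$ and $x\notin\Omega$, then $\xi(x)-\xi(x_*)\ge\frac1{16}$. So \ref{G4} follows from $\iint|\xi(x)-\xi(x_*)|^2|x-x_*|^{-n}\le C\|d\xi\|^2$.
\end{proof}

Along a sequence of good charts with $\eps\to0$, H\"older's inequality and $p>2$ give
\begin{equation}\label{eq:bad}
\begin{gathered}
\int_{M\setminus\Omega}(1+|d\chi|)=o(\eps^2),\qquad\|\psi\|_{L^2(M\setminus\Omega)}\le o(1)\|\psi\|_{H^1},\\
\int_{M\setminus\Omega}(1+|d\chi|)|\psi|\le o(\eps)\|\psi\|_{H^1}.
\end{gathered}
\end{equation}
If the functions $\psi$ are bounded in $H^1(M)$, then $\chi\psi$ is bounded in $H^1(S^n)$ by \ref{G3}. So a subsequence has a \emph{limit} $\psi_\infty\in H^1(S^n)$, in the sense that
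$$
\chi\psi\to\psi_\infty\text{ in }L^2,\qquad\chi\,d\psi\rightharpoonup d\psi_\infty,\qquad\|\psi\|_{L^2(M)}\to\|\psi_\infty\|.
$$
If the $\psi$ are also uniformly bounded, \ref{G3} is not needed for this.

\subsection{The conformal Laplacian}
In the rest of this section $Y(M,[g])\ge Y_n/2$. Put
$$
L=L_g=\kappa^{-1}\Big(-\tfrac{4(n-1)}{n-2}\Delta+R_g\Big),\qquad T=T_g=L^{-1}.
$$
The first two eigenvalues of $L_0=L_{g_0}$ are $1$ and $q$. The second eigenspace consists of the first spherical harmonics.

\begin{lemma}\label{lem:green}
Let $\fd(g)\le\eps\to0$, and fix good charts. Then $T:L^n\to L^\infty$ and $T^l:L^2\to L^\infty$, for some $l=l(n)$, are uniformly bounded. The eigenvalues and eigenspaces of $L$ converge to those of $L_0$. For $\varphi\in C^\infty(S^n)$, the function $\cE\varphi=T(\chi L_0\varphi)$ satisfies
$$
\|\cE\varphi-\chi\varphi\|_{H^1}\le C_\varphi\eps,\qquad\min\varphi-o(1)\le\cE\varphi\le\max\varphi+o(1).
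$$
\end{lemma}
\begin{proof}
By \eqref{eq:sob}, $L$ is uniformly coercive on $H^1$, and Moser iteration gives the mapping properties. The compactness above and the test functions $\chi\varphi$ give spectral convergence by the min-max principle. Integration by parts in the chart shows that $L(\chi\varphi)-\chi L_0\varphi$ is $O(\eps)$ in $H^{-1}$, which gives the first estimate. For $t>\max\varphi$, the set $\{\cE\varphi>t\}$ therefore has volume $o(1)$. Since $\Delta\cE\varphi$ is bounded in $L^n$, Stampacchia's estimate gives $\sup\cE\varphi\le t+C\vol\{\cE\varphi>t\}^{1/n}$. Apply the same argument to $-\varphi$.
\end{proof}

\subsection{Balanced metrics}
\begin{definition}[Balanced metrics]\label{def:balanced}
Fix a small closed interval about $q$ containing no other eigenvalue of $L_0$. Let $\pi_g$ be the spectral projection of $L_g$ for this interval. The metric $g$ is \emph{balanced} if $R_g-\kappa$ lies in the range of $\pi_g$.
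\end{definition}

When the defect is small, this range has dimension $n+1$, and the $L^2$ and $L^\infty$ norms on it are uniformly equivalent.

\begin{lemma}\label{lem:ift}
There is $c>0$ such that the following holds if $\fd(g)$ is small. The functions $u$ with $\|u-1\|_\infty<c$ for which $u^{4/(n-2)}g$ is balanced form a smooth $(n+1)$-dimensional submanifold of $C^0(M)$. It is a graph over an open subset of the range of $\pi_g$, with uniform derivative bounds. Exactly one of its points has $\pi_g(u-1)=0$. The corresponding metric $\cB(g)$ satisfies
$$
\|u-1\|_\infty+\fd(\cB(g))\le C\fd(g).
$$
It depends smoothly on the conformal factor of $g$, with uniform bounds in $C^0(M)$ for derivatives of every order.
\end{lemma}
\begin{proof}
For the metric $u^{4/(n-2)}g$ the Green operator is $T_u\eta=u^{-1}T(u^q\eta)$. The identity
$$
(\zeta-T)^{-1}=\sum_{i<l}\zeta^{-i-1}T^i+\zeta^{-l}T^l(\zeta-T)^{-1}
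$$
turns resolvent bounds on $L^2$ into bounds on $C^0$. So $T_u$ and its Riesz projection $\pi_u$ are bounded holomorphic functions of $u$ on a fixed ball about $1$ in $C^0(M;\mathbb C)$. For $u$ near $1$, the balancing condition is equivalent to
$$
(1-\pi_1)(1-\pi_u)(T_u1-1)=0.
$$
At $u=1$ the left side is $O(\fd)$, and its derivative is $(1-\pi_1)(qT-1)+O(\fd)$. This is uniformly invertible on $\ker\pi_1$. The implicit function theorem gives the graph, the derivative bounds and $\|u-1\|_\infty\le C\fd$.

A solution satisfies $Lu=(1+\eta)u^q$, with $\eta$ in the range of $\pi_u$ and $\|\eta\|_\infty\le C\|T_u1-1\|_\infty$. Elliptic regularity, applied to $u$ together with the eigenfunctions, shows that $u$ is smooth. For $\cB(g)$ we get $\|\eta\|_\infty+\|L(u-1)\|\le C\fd$. Hence $\|u-1\|_{H^1}\le C\fd$, and a good chart of $g$ gives $\fd(\cB(g))\le C\fd$.
\end{proof}

For a metric $g=g_0+k$ the scalar curvature has the divergence structure
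\begin{equation}\label{eq:div}
(R_g-\kappa)\,dv_g=\big[\Div_{g_0}(\mathsf A(k)\nabla k)+\mathsf B(k)(\nabla k,\nabla k)+\mathsf C(k)\big]dv_{g_0},
\end{equation}
with smooth coefficients and $\mathsf C(0)=0$. Every symmetric tensor $h\in H^1$ on $S^n$ decomposes as $h^{TT}+\mathcal L_Vg_0+\phi g_0$, where $h^{TT}$ is transverse and traceless \cite[Chapter 4]{Bes87}.

\begin{lemma}\label{lem:limit}
Consider balanced metrics with $\|R-\kappa\|_\infty\le C\eps\to0$ and charts satisfying \ref{G1} and \ref{G2}. Suppose that $k/\eps\rightharpoonup h$ in $H^1$. Then $\|R-\kappa\|_\infty=o(\eps)$. After composing the embeddings with diffeomorphisms of $S^n$ that tend to the identity in $C^2$, the limit $h$ is replaced by $h^{TT}$. This changes $\|k-\eps h\|_{H^1}$ and $\|d\chi\|$ by $o(\eps)$.
\end{lemma}
\begin{proof}
The functions $(R-\kappa)/\eps$ have as limit a first harmonic $\eta$. Test \eqref{eq:div} with $\chi\varphi$ and divide by $\eps$. In the limit, $\eta$ equals the linearized scalar curvature of $h$, which is $-(n-1)(\Delta+n)\phi$. This is orthogonal to the first harmonics. So $\eta=0$, and $\phi g_0=-\nabla^2\phi$ is a Lie derivative. Hence $h=h^{TT}+\mathcal L_Vg_0$ with $V\in H^2$. Choose smooth fields tending to $V$ in $H^2$ whose $C^4$ norms grow sufficiently slowly. Their time-$\eps$ flows are the required diffeomorphisms.
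\end{proof}

\section{Improvement of the defect}

The round metric is a critical point of
$$
\cH(g)=\int_M\big(R_g-(n-1)(n-2)\big)\,dv_g.
$$
We first treat sequences whose limit tensor vanishes.

\begin{proposition}\label{prop:comparison}
Consider a sequence satisfying \eqref{eq:sob}, with good charts at scales $\eps\to0$. Assume that $\|k\|=o(\eps)$ and that, for all $\psi$,
\begin{equation}\label{eq:R}
\Big|\int(R_g-\kappa)\psi\Big|\le o(\eps)\|\psi\|_{H^1},\qquad\Big|\int(R_g-\kappa)\psi^2\Big|\le o(1)\|\psi\|^2_{H^1}.
\end{equation}
Then $\cH(g)\le\cH(g_0)+o(\eps^2)$. If $\cH(g)=\cH(g_0)+o(\eps^2)$, then $\fe(g)=o(\eps)$.
\end{proposition}

\subsection{Almost linear functions on the cone}
Let $S^1=\R/10\mathbb Z$, and fix a smooth positive function $a$ on it with $a(s)=s$ on $[1,9]$. Equip $Z=M\times S^1$ and $Z_0=S^n\times S^1$ with
$$
\hat g=ds^2+a^2g,\qquad\hat g_0=ds^2+a^2g_0.
$$
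Then $R_{\hat g}=R_{\hat g_0}+a^{-2}(R_g-\kappa)$, and $R_{\hat g_0}$ depends only on $s$. The model $Z_0$ contains the flat annulus $\mathcal A=\{1\le|x|\le9\}\subset\R^N$. We still write $\Omega$ for $\Omega\times S^1$. Integration in $s$ transfers \ref{G3}, \eqref{eq:bad} and the notion of limit to $Z$.

Choose smooth functions $\ell_1,\dots,\ell_N$ on $Z_0$, small in $C^1$, with $\ell_i=c_0x_i$ on $\mathcal A$ for a fixed $c_0>0$. For $\ell=\ell_i$, put $V_0=\nabla\ell/(2\sqrt{1+|d\ell|^2})$, computed in $\hat g_0$. By Lemma \ref{lem:exist} we can solve on $(Z,\hat g)$
\begin{equation}\label{eq:u}
2\Div V=u-\chi\ell+2\chi\Div_{\hat g_0}V_0,\qquad V=\frac{\nabla u}{2W}.
\end{equation}
Both $u=u_i$ and $\Div V$ are uniformly bounded. Put $\Gamma=\Gamma_i=\frac18W^{-6}|\nabla^2u|^2$.

\begin{lemma}\label{lem:linear}
One has $\|u-\chi\ell\|+\|\min(1,|du-\chi\,d\ell|)\|=o(\eps)$. Consequently $\|V-\chi V_0\|=o(\eps)$, and $\Div V$ is $o(\eps)$ in $L^2(M\times[1,9])$.
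\end{lemma}
\begin{proof}
Put $A(\xi)=\xi^\sharp/\sqrt{1+|\xi|^2}$, $\zeta=du-\chi\,d\ell$ and $B=2\chi\,(dv_{\hat g_0}/dv_{\hat g})V_0$. Then
$$
\Div(A(du)-B)=u-\chi\ell+O(\chi|k|+|d\chi|).
$$
Multiply by the bounded function $u-\chi\ell$ and integrate. Since $A$ and $B$ are bounded, \eqref{eq:bad} gives
$$
\tfrac12\|u-\chi\ell\|^2+\int\zeta(A(du)-B)\le o(\eps^2).
$$
Convexity gives $\zeta(A(du)-A(\chi\,d\ell))\ge c\min(|\zeta|^2,|\zeta|)$. The field $B-A(\chi\,d\ell)$ is $o(\eps)$ in $L^2$. Its pointwise norm is at most $c/2$, because $\ell$ is small. So its contribution can be absorbed.
\end{proof}

\subsection{The local comparison}
Fix a large integer $m=m(n)\ge6n+2$. For $y\in\mathcal A$ with $|y|=5$, put
$$
\varrho=1-|x-y|^2,\qquad\varphi=\varrho_+^m,\qquad\gamma=\varphi^2.
$$
With $\partial^2$ the Euclidean Hessian and a colon denoting contraction, define
$$
\cI(y)=\int_Zs^{-2}(R_g-\kappa)\chi^2\gamma\,dv_{\hat g}+\int_\Omega(\hat g^{-1}+\hat g_0^{-1}):\partial^2\gamma\,dv_{\hat g}.
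$$

\begin{lemma}\label{lem:local}
For every sequence of centers $y$, one has $\cI(y)\le o(\eps^2)$. If $\cI(y)=o(\eps^2)$, then for each $i$ there are Lipschitz functions $\psi\ge0$ on $Z$ with
$$
\|\psi-\chi\varphi\|^2+\|d\psi-\chi\,d\varphi\|^2+\int\Gamma_i\psi^2=o(\eps^2).
$$
\end{lemma}
\begin{proof}
\emph{Step 1: the potential.}
Let $g'^{-1}=\hat g^{-1}-V\otimes V$. On $\mathcal A$ the tensor $g_0'^{-1}=\hat g_0^{-1}-V_0\otimes V_0$ is constant. Write it as $J^2$, with $J$ symmetric and positive, and let $\Delta'$ be its Laplacian.

Choose $x_*$ as in \ref{G4} with $|x_*-y/5|\to0$, and put $z_*=(x_*,7)$ and $r_*=\dist_{\hat g_0}(z_*,\cdot)$. Extend $J(x-y)$ from $B_1(y)$ to a smooth map $\Theta:Z_0\setminus\{z_*\}\to\R^N$ with
$$
C^{-1}\le r_*|\Theta|\le C,\qquad r_*^2|d\Theta|\le C\qquad\text{outside }B_1(y).
$$
This is possible by Hopf's theorem: take $\Theta$ constant outside $B_3(y)$, with a pole at $z_*$ whose degree cancels that of the zero at $y$.

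Put $\tau=\eps^{1/(2n)}$. Let $\varrho_\tau$ be a smooth function on $Z_0$ with bounded gradient, equal to $\varrho$ where $\varrho\ge\tau$ and lying in $[\tau/2,\tau]$ elsewhere. The map $f=4m\Theta/\varrho_\tau$ satisfies $|df|\le Cm^{-1}|f|^2+Cm$, with $C$ independent of $m$. On $Z\setminus\{z_*\}$ define
$$
\Pi=|\chi f|^2-2|d(\chi f)|_{\tr,g'}.
$$
For large $m$ we have $\Pi\ge\frac12|f|^2$ near $z_*$. Decrease $\Pi$ there, keeping this inequality, so that $\Pi=\frac12|f|^2$ in a smaller neighborhood. Then $\Pi\ge\frac12|f|^2-C$ on $\Omega$, and Proposition \ref{prop:callias} applies to $(Z,g',\chi f,\Pi)$.

On $\{0<\chi<1\}$ we have $|\Pi|\le C(1+|f|^2+|f||d\chi|)$. By \ref{G4} and \eqref{eq:sob} on each slice, the integral of $|f|^2v^2$ over this set is at most $C\tau^{-2}\eps^{2/n}\|v\|_{H^1}^2$. With \ref{G3} this gives
\begin{equation}\label{eq:Pibad}
\int_{Z\setminus\Omega}(|\Pi|+|\chi f|^2)v^2\le o(1)\|v\|^2_{H^1}.
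\end{equation}

On $\{\varrho\ge\tau\}$ we have $f=J\partial\Phi$, where $\Phi=-\log\gamma$ is uniformly convex. Put $E=g'^{-1}-g_0'^{-1}$. By Lemma \ref{lem:linear}, $\chi E$ is $o(\eps)$ in $L^2(B_1(y))$. The trace norm of $df$ for $g_0'$ is $\Delta'\Phi$. Expanding the trace of a square root gives
\begin{equation}\label{eq:Pi}
\Pi=4\Delta'\varphi/\varphi-E:\partial^2\Phi+O(\varrho^{-8}|E|^2)\qquad\text{on }\Omega\cap\{\varrho\ge\tau\}.
\end{equation}
On $\{0<\varrho<\tau\}$, the quantities $\Pi\varphi$, $\varphi$, $d\varphi$ and $\partial^2\varphi$ are $O(\tau^{m-2}(1+|d\chi|))$. Since $\tau^{m-2}\le\eps^3$, they are negligible below.

\emph{Step 2: the test function.}
The operator $D\psi=2V\psi+\psi\Div V$ is skew-adjoint. For $\mu=\psi^2dv_{\hat g}$ one has $P(V)=D^2\psi/\psi$. So Lemma \ref{lem:stretch} gives
$$
\cS(g',\mu)+\Pi\ge\psi^{-1}(-4\Delta+D^2+R_{\hat g}+\Gamma+\Pi)\psi.
$$
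The operator on the right is elliptic, because $|V|\le\frac12$. Let $\psi$ be its positive first Dirichlet eigenfunction on the complement of a very small ball about $z_*$, extended by zero. If the eigenvalue were positive, a smooth approximation of $\mu$ would contradict Proposition \ref{prop:callias}. Hence
\begin{equation}\label{eq:Q}
Q(\psi)+\int\Gamma\psi^2\le0,\qquad Q(\psi):=\int4|d\psi|^2-(D\psi)^2+(R_{\hat g}+\Pi)\psi^2.
\end{equation}
Normalize $\psi=\chi\varphi+v$ with $v\perp\chi\varphi$. Put
$$
w=d\psi-\chi\,d\varphi=dv+\varphi\,d\chi,\qquad\vartheta=\|w\|+\|v\|+\|\chi fv\|.
$$
Then $\|v\|_{H^1}\le C(\vartheta+\eps)$.

\emph{Step 3: expansion.}
We claim that
\begin{equation}\label{eq:expand}
\begin{gathered}
Q(\psi)=\cI(y)+Q_1+o(\eps^2+\vartheta^2),\\
Q_1:=\int4|w|^2-(2w(V)+v\Div V)^2+(R_{\hat g_0}+\Pi)v^2.
\end{gathered}
\end{equation}
By \eqref{eq:R} and \ref{G3}, the part of $Q$ containing $R_g-\kappa$ equals the first term of $\cI$, up to the stated error. Expand the rest using $(\psi,d\psi)=\chi(\varphi,d\varphi)+(v,w)$. The terms quadratic in $(v,w)$ give $Q_1$.

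The other terms are supported in $B_1(y)$, where $R_{\hat g_0}=0$ and $\Div V$ is $o(\eps)$ in $L^2$. By \eqref{eq:Pi} and \eqref{eq:bad}, the cross terms equal
$$
8\int\chi\big(\langle d\varphi,w\rangle_{g_0'}+v\Delta'\varphi\big)dx+o(\eps)(\eps+\vartheta).
$$
After integration by parts this integral is $O(\int|d\chi|(1+|v|))$, which is also an admissible error.

For the terms free of $(v,w)$, use \eqref{eq:Pi} and $\partial^2\gamma=4\,d\varphi\otimes d\varphi-\gamma\,\partial^2\Phi$. They equal
$$
\int_\Omega\big[(g'^{-1}+g_0'^{-1}):\partial^2\gamma-2(\Div V)V_0\gamma\big]dv_{\hat g}+o(\eps^2).
$$
Since $V_0$ is constant, the integrand is
$$
(\hat g^{-1}+\hat g_0^{-1}):\partial^2\gamma-\partial^2\gamma(V-V_0,V-V_0)-2\Div\big((V_0\gamma)V\big).
$$
The second term integrates to $o(\eps^2)$ by Lemma \ref{lem:linear}. So does the third, after replacing $1_\Omega$ by $\chi$ and using \eqref{eq:bad}. This proves \eqref{eq:expand}.

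\emph{Step 4: coercivity.}
By \eqref{eq:Pibad},
\begin{equation}\label{eq:garding}
Q_1\ge c\vartheta^2-C\|v\|^2-o(\eps^2).
\end{equation}
Suppose that $\eps/\vartheta$ is bounded. We claim that $\liminf Q_1/\vartheta^2>0$. Otherwise, by \eqref{eq:garding}, $v/\vartheta$ has a nonzero limit $v_\infty\perp\varphi$, where we also pass to the limit in $y$. The form $\varphi\,d\chi$ is supported in a set of vanishing volume, so $\chi w/\vartheta\rightharpoonup dv_\infty$. The bound on $\chi fv$ shows that $v_\infty\in H_0^1(B_1(y))$. Lower semicontinuity and Fatou's lemma give
$$
0\ge\int_{B_1(y)}|dv_\infty|_{g_0'}^2+\frac{\Delta'\varphi}{\varphi}v_\infty^2=\int_{B_1(y)}\varphi^2\,|d(v_\infty/\varphi)|^2_{g_0'}.
$$
So $v_\infty$ is a multiple of $\varphi$, which is impossible.

Combine \eqref{eq:Q} and \eqref{eq:expand}. If $\eps/\vartheta$ is bounded along a subsequence, then $\cI(y)\le-c\eps^2$ along it, for some $c>0$. If $\vartheta=o(\eps)$, then \eqref{eq:garding} gives $\cI(y)+\int\Gamma\psi^2\le o(\eps^2)$. Both assertions follow.
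\end{proof}

\subsection{Construction of the next chart}
\begin{proof}[Proof of Proposition \ref{prop:comparison}]
The average of $\gamma$ over $|y|=5$ is a radial function $\bar\gamma(s)$, and $\partial^2\bar\gamma=\bar\gamma''ds^2+s\bar\gamma'g_0$. Put $I=\int\bar\gamma s^{n-2}ds>0$. Integration by parts in $s$ shows that the average of $\cI$ is
$$
I\int_M\chi^2(R_g-\kappa)\,dv_g+I\int_\Omega\big(\kappa-(n-1)\tr_gg_0\big)\,dv_g.
$$
By \eqref{eq:R}, the factor $\chi^2$ can be dropped at a cost of $o(\eps^2)$. Also
$$
\tr_gg_0\,dv_g=(n-2)\,dv_g+(2+O(|k|^2))\,dv_{g_0}.
$$
So the average is $I(\cH(g)-\cH(g_0))+o(\eps^2)$, and Lemma \ref{lem:local} gives the first assertion.

Now assume $\cH(g)=\cH(g_0)+o(\eps^2)$. Then $\cI/\eps^2\to0$ in measure on $\{|y|=5\}$. Choose a bounded number of centers with $\cI(y)=o(\eps^2)$ whose balls of radius $\frac12$ cover the shell $|s-5|\le\frac1{10}$. For each $i$, add the corresponding functions $\psi$ of Lemma \ref{lem:local}. On the shell in $Z$, the sum exceeds a fixed positive constant outside a set of volume $o(\eps^2)$. On that set its gradient is $o(\eps)$ in $L^2$.

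Take cutoffs of these $N$ sums and multiply them. We obtain a function $\zeta$ on the shell, with values in $[0,1]$, such that
$$
\vol\{\zeta<1\}+\int|d\zeta|^2+\sum_i\int\zeta^2\Gamma_i=o(\eps^2).
$$
Fix a slice $M\times\{s\}$ on which this estimate and those of Lemma \ref{lem:linear} hold. Let $\mathbf u=c_0^{-1}(u_1,\dots,u_N)$. On the slice put $F=\mathbf u/s$, $F'=\partial_s\mathbf u$ and $H=|\nabla^2_{\hat g}\mathbf u|$. The formulas for the Hessian on a cone give
\begin{equation}\label{eq:hess}
\nabla_g^2F+F'g=O(H),\qquad d(F'-F)=O(H).
\end{equation}
Define
$$
\varsigma=|dF\cdot dF-g|^2+|F\cdot dF|^2+(|F|^2-1)^2+|F'-F|^2.
$$
Lemma \ref{lem:linear} gives $\int\min(1,\varsigma)=o(\eps^2)$. On $\{\varsigma\le1\}$ the gradients of the $u_i$ are bounded, so $H^2\le C\sum\Gamma_i$. By \eqref{eq:hess}, each of the four tensors in $\varsigma$ has derivative $O(\sqrt\varsigma+H)$ there. Hence, for small fixed $c$, the map $\bar F=F/|F|$ is a local diffeomorphism from $\{\varsigma<c\}$ to $S^n$, with
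\begin{equation}\label{eq:newmetric}
|\bar F^*g_0-g|\le C\sqrt\varsigma,\qquad|\nabla^g(\bar F^*g_0)|\le C(\sqrt\varsigma+H).
\end{equation}
The cutoff $\chi_1=\zeta\beta(\varsigma/c)$ satisfies $\vol\{\chi_1<1\}+\|d\chi_1\|^2=o(\eps^2)$.

It remains to make $\bar F$ injective. On $S^n$ put
$$
j(x)=\Big(\sum_{\bar F(x')=x}\chi_1(x')^2\Big)^{1/2}.
$$
The Cauchy--Schwarz inequality and the area formula give $\|dj\|=o(\eps)$ and $\int j^2\to\omega$. Outside a set of measure $o(\eps^2)$, $j^2$ is an integer. The Poincar\'e inequality on $S^n$ therefore gives $\|j-1\|=o(\eps)$.

The map $\bar F$ is injective on $U'=\{\chi_1>\frac9{10},\ j^2\circ\bar F<\frac32\}$. Put
$$
\chi'=\beta(8(1-\chi_1))\,\beta(8|j\circ\bar F-1|).
$$
This function has compact support in $U'$, and $\|d\chi'\|=o(\eps)$. Since $\int_{\{|j-1|>1/64\}}(1+j^2)=o(\eps^2)$, the complement of $\{\chi'=1\}$ has volume $o(\eps^2)$ in both $M$ and $S^n$. With \eqref{eq:newmetric}, the chart $(U',\bar F,\chi')$ shows that $\fe(g)=o(\eps)$.
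\end{proof}

\subsection{The defect estimate}
\begin{proof}[Proof of Theorem \ref{thm:defect}]
Otherwise there is a sequence of balanced metrics with $0<\eps=\fd(g)\to0$ and $\delta=o(\eps^2)$. Take good charts. By Lemma \ref{lem:limit}, $\|R_g-\kappa\|_\infty=o(\eps)$, and we may assume that $k/\eps\rightharpoonup h=h^{TT}$. Since $\tr h=0$, we have $\vol(M)=\omega+o(\eps)$. Hence
\begin{equation}\label{eq:lower}
\cH(g)\ge(Y_n-\delta)\vol(M)^{\frac{n-2}n}-(n-1)(n-2)\vol(M)=\cH(g_0)-o(\eps^2).
\end{equation}

Choose smooth transverse traceless tensors $\bar h\to h$ in $H^1$, so slowly that $\Lambda=1+\|\bar h\|_{C^2}$ satisfies $\eps\Lambda^2\to0$. The metrics
$$
g^\flat=g-\eps\chi\bar h
$$
have good charts with $k^\flat=k-\eps\chi\bar h$, and $\|k^\flat\|=o(\eps)$. Subtract the identities \eqref{eq:div} for $g^\flat$ and $g$. The linearized scalar curvature of $\bar h$ vanishes. So, with $e=\eps+|k|+|\nabla k|+|d\chi|$, every test function $\eta$ satisfies
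$$
\Big|\int\eta(R_{g^\flat}-\kappa)\,dv_{g^\flat}-\int\eta(R_g-\kappa)\,dv_g\Big|\le C\eps\Lambda^2\int_{\spt\chi}e|d\eta|+(e+e^2)|\eta|.
$$
On $\spt\chi$ we have $\|e\|\le C\eps$ and $\|e\psi\|\le C\|\psi\|_{H^1}$. Taking $\eta=\psi$ and $\eta=\psi^2$ shows that $g^\flat$ satisfies \eqref{eq:R}. By Proposition \ref{prop:comparison}, $\cH(g^\flat)\le\cH(g_0)+o(\eps^2)$.

Next use \eqref{eq:div} to compute $\cH(g)-\cH(g^\flat)$. The difference of the divergence terms integrates to zero. The zeroth-order term has no linear part, because $g_0$ is critical. The difference of the gradient terms is
$$
\int\mathsf B(k)\big(\nabla(k-k^\flat),\nabla(k+k^\flat)\big)+o(\eps^2).
$$
After division by $\eps$, the first argument converges strongly to $\nabla h$ and the second weakly. So the limit is half the second variation of $\cH$, which is given by \cite[Theorem 4.60]{Bes87}:
$$
\eps^{-2}\big(\cH(g)-\cH(g^\flat)\big)\longrightarrow-\frac14\int_{S^n}|\nabla h|^2+2|h|^2.
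$$
With \eqref{eq:lower} this forces $h=0$. We may then take $g^\flat=g$, and the equality case of Proposition \ref{prop:comparison} gives $\fe(g)=o(\eps)$. Thus $\fd(g)=o(\eps)$, a contradiction.
\end{proof}

\section{Construction of the filling}

Fix $(M,g)$ with $Y(M,[g])\ge Y_n-\delta$ and $\delta$ small. Let $X'$ be the set of balanced metrics $x\in[g]$ with $\fd(x)\le\eps_0$. For $x=u^{4/(n-2)}g$ put
$$
b(x)=\int_Mu\,dv_g,\qquad\eps(x)=\big(\fd(x)^2+b(x)\big)^{1/2}.
$$
H\"older's inequality gives $b\le C\vol(M,g)^{1-1/p}$, so after scaling $g$ we have $b\le\delta$. By Theorem \ref{thm:defect},
$$
0<\eps(x)\le C\sqrt\delta\qquad\text{on }X'.
$$
For each $x$ fix a good chart at scale $\eps(x)$.

\subsection{The manifold of balanced metrics}
The assignment $x\mapsto\sqrt{dv_x}$ maps a conformal class into the Hilbert space of half-densities. On $S^n$, the unit round metrics in $[g_0]$ form the homogeneous space $\Hy=SO_0(n+1,1)/SO(n+1)$. The induced metric on $\Hy$ is invariant, so a fixed multiple $g_\Hy$ of it has curvature $-1$. These round metrics are
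$$
g_z=u_z^{4/(n-2)}g_0,\qquad u_z(\xi)=e^{-\frac{n-2}2B_\xi(z)},\qquad z\in\Hy,
$$
where $B_\xi$ is the Busemann function of $\xi\in S^n$ that vanishes at the base point $0$. Let $g_X$ be the same multiple of the induced metric on any manifold of balanced metrics.

\begin{lemma}\label{lem:family}
Let $\tilde g_z$, $z\in B_{D+1}\subset\Hy$, be a smooth family in $[g]$. Assume that, for every $l\ge1$, the $l$-th derivatives in $z$ of the logarithm of the conformal factor are bounded in $C^0(M)$ by a constant $C_l$. Assume also that
$$
\fd(\tilde g_z)\le\eta,\qquad\Big|\int_M\sqrt{dv_{\tilde g_z}dv_{\tilde g_{z'}}}-\int_{S^n}\sqrt{dv_{g_z}dv_{g_{z'}}}\Big|\le\eta.
$$
If $\eta$ is small, then $z\mapsto\cB(\tilde g_z)$ is a local diffeomorphism from $B_D$ into the balanced metrics. It pulls $g_X$ back to a metric within $C\eta^{1/2}$ of $g_\Hy$ in $C^5$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:ift}, the inner products for the family $\cB(\tilde g_z)$ differ from the model ones by $O(\eta)$. They have bounded derivatives of all orders in $(z,z')$. By interpolation the difference is $O(\eta^{1/2})$ in $C^7$. The pulled-back metric is a fixed multiple of the mixed second derivative on the diagonal. In particular the map is an immersion between manifolds of dimension $n+1$.
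\end{proof}

For $x\in X'$, use the operator $\cE$ of the metric $x$ to define
$$
\tilde u_z=1+\cE(u_z-1),\qquad\Xi_x(z)=\cB\big(\tilde u_z^{4/(n-2)}x\big).
$$

\begin{proposition}\label{prop:X}
Fix $D$. If $\delta$ is small enough, then $\Xi_x:B_D\to X'$ is a local diffeomorphism with $\Xi_x(0)=x$ and
\begin{equation}\label{eq:pinch}
\|\Xi_x^*g_X-g_\Hy\|_{C^5(B_D)}\le C_D\,\eps(x)^{1/n}.
\end{equation}
In particular $(X',g_X)$ is a complete $(n+1)$-manifold. Along any sequence with $\delta\to0$, a subsequence satisfies
\begin{equation}\label{eq:b}
\frac{b(\Xi_x(z))}{b(x)}\longrightarrow\int_{S^n}u_z\,d\varpi\quad\text{in }C^2_{\mathrm{loc}}(\Hy)
\end{equation}
for a probability measure $\varpi$.
\end{proposition}
\begin{proof}
Write $\eps=\eps(x)$. By Lemma \ref{lem:green}, $\log\tilde u_z$ and its $z$-derivatives are bounded, and
\begin{equation}\label{eq:approx}
\|\tilde u_z-\chi u_z\|_{H^1}+\|L_x\tilde u_z-\tilde u_z^q\|\le C_D\eps.
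\end{equation}
Here we used $L_x\tilde u_z=R_x/\kappa+\chi(u_z^q-1)$. So the scalar curvature of $\tilde u_z^{4/(n-2)}x$ is bounded and lies within $C_D\eps^{2/n}$ of $\kappa$ in $L^n$. To get a chart for this metric, cut off where $\tilde u_z/u_z$ is not close to $1$, and identify $(S^n,g_z)$ with $(S^n,g_0)$. This gives $\fe\le C_D\eps$. The inner products of half-densities are within $C_D\eps$ of the model ones. So Lemma \ref{lem:family} applies with $\eta=C_D\eps^{2/n}$. The image has defect at most $\eps_0$, so it lies in $X'$. Every geodesic of $X'$ can therefore be continued for a fixed time, which is completeness.

The left side of \eqref{eq:b} is the integral of $(1+o(1))\tilde u_z$ against a probability measure $\varpi_x$ on $M$. By Lemma \ref{lem:green}, any limit of the functionals $\varphi\mapsto\int\cE\varphi\,d\varpi_x$ lies between $\min\varphi$ and $\max\varphi$. It is therefore a probability measure. The derivative bounds upgrade pointwise convergence in $z$ to $C^2$ convergence.
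\end{proof}

\subsection{The collar}
In this subsection constants may depend on $(M,g)$.

\begin{proposition}\label{prop:collar}
For small $r_0$ there is a proper embedding $\Psi:M\times(0,r_0]\to X'$ such that
$$
\Psi^*g_X=r^{-2}(dr^2+g)+O(r^{1/8}),\qquad\fd\le Cr^{1/4},\qquad b\asymp r^{(n-2)/2},\qquad\partial_rb>0.
$$
The first error is measured in $C^5$ with respect to $r^{-2}(dr^2+g)$.
\end{proposition}
\begin{proof}
Choose a smooth function $\rho^2$ on $M\times M$ which is the squared distance near the diagonal and is positive off it. For $\xi\in M$ put
$$
U=\Big(\frac{2r}{r^2+\rho^2(\xi,\cdot)}\Big)^{\frac{n-2}2},\qquad u=T_g(U^q),\qquad g_{\xi,r}=u^{\frac4{n-2}}g.
$$
In normal coordinates one finds $|L_gU-U^q|\le CU$. The Green function of $L_g$ is positive and comparable to $\rho^{2-n}$. Hence
$$
u\asymp U,\qquad|u-U|\le C(r+\rho)U,\qquad\|u-U\|_{H^1}\le C\|U\|\le Cr^{1/2}.
$$
The scalar curvature of $g_{\xi,r}$ is $\kappa(U/u)^q$. Normal coordinates and stereographic projection on $\{\rho<r^{1/2}\}$, with a linear cutoff on the outer half, give $\fd(g_{\xi,r})\le Cr^{1/4}$.

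The derivatives of $U^q$ in $(\xi,r)$, measured in $r^{-2}(dr^2+g)$, are bounded by multiples of $U^q$. Since $T_g$ is positive, the same holds for $u$. On parameter balls of fixed radius, the inner products of half-densities are within $Cr^{1/4}$ of those of the Euclidean bubbles. The latter form the half-space model of $\Hy$. So Lemma \ref{lem:family} applies to $\Psi(\xi,r)=\cB(g_{\xi,r})$.

If two parameters with $r,r'\to0$ have the same image, their bubbles are asymptotically equal in $L^p$. Their hyperbolic distance then tends to zero. They coincide, since $\Psi$ is a uniformly $C^2$ immersion into Hilbert space. So $\Psi$ is injective for small $r_0$.

Finally,
$$
b(\Psi(\xi,r))=(1+o(1))\int U^q\,T_g1=(c+o(1))\,r^{(n-2)/2}(T_g1)(\xi)
$$
with $c>0$. This gives properness. The second derivative of $\log b$ in $\log r$ is bounded, so $r\partial_r\log b\to(n-2)/2$.
\end{proof}

\subsection{The handle decomposition}
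Let $X$ be the component of $X'$ containing the collar.

\begin{proposition}\label{prop:handles}
Adding $M\times\{0\}$ to the collar makes $X$ the interior of a compact manifold $\overline X$ with boundary $M$. It is built from handles of index at most $n/2$.
\end{proposition}
\begin{proof}
We first show that $\{b\ge c\}$ is compact for $c>0$. Let $u_i^{4/(n-2)}g$ lie in this set. Below, $\eta$ denotes quantities that tend to zero with $\delta$. We have
$$
|L_gu_i-u_i^q|\le\eta u_i^q,\qquad\int u_i^p\le\omega+\eta.
$$
A subsequence converges weakly in $H^1(M,g)$ to some $u$, and $u\ne0$ because $\int u\ge c$. Testing $L_gu\le(1+\eta)u^q$ with $u$ and using the Yamabe inequality gives $\int u^p\ge\omega-\eta$. By the Brezis--Lieb lemma, $\limsup\|u_i-u\|_{L^p}\le\eta$.

So the potentials $u_i^{q-1}$ are uniformly small in $L^{n/2}$ on small balls. Moser iteration and the Harnack inequality show that a subsequence of $\log u_i$ converges uniformly. By Lemma \ref{lem:ift}, late terms are joined by short paths of balanced metrics. These paths stay in $X'$, which is open and complete. So the subsequence converges in $X'$.

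For the limit $b_\infty$ in \eqref{eq:b}, the identity $\nabla^2B_\xi=g_\Hy-dB_\xi^2$ gives
$$
\nabla^2b_\infty(0)=\frac{n-2}2\Big(\frac n2\int dB_\xi^2\,d\varpi-g_\Hy\Big).
$$
The integral is nonnegative and has trace one. So the bracket has trace at most $-\frac12$ on every subspace of dimension greater than $n/2$. For small $\delta$, $\nabla^2b$ therefore has at most $n/2$ nonnegative eigenvalues at every point. A small perturbation of $-\log b$ is a proper Morse function on $X$, bounded below and monotone along the collar, with all indices at most $n/2$.

Choose a high regular level. One of its components $\Sigma$ is a graph over $M$ in the collar. Let $K$ be the component of the sublevel set which contains $\Sigma$. It is built from its boundary by handles of index at least two, so $\partial K$ is connected and equals $\Sigma$. Thus $X$ is the union of $K$ and the part of the collar beyond $\Sigma$.
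\end{proof}

\section{Construction of the Einstein metric}\label{sec:einstein}

\subsection{Decay of the defect}
\begin{proposition}\label{prop:decay}
Consider a sequence of manifolds and points $x\in X$ with $\delta\to0$. Along a subsequence there is a continuous function $\Lambda$ on $\Hy$ such that
$$
\limsup\frac{\eps(\Xi_x(z))^2}{\eps(x)^2}\le\Lambda(z)\qquad\text{for every }z\in\Hy,
$$
and the mean of $\Lambda$ over $\partial B_D$ is at most $Ce^{-D/(n+1)}$.
\end{proposition}
\begin{proof}
Write $\eps=\eps(x)$ and work in the chart of $x$. Assume that $k/\eps\rightharpoonup h$, and that $\eps^{-2}(|\nabla k|^2+|d\chi|^2)\,dv_{g_0}$ converges to a measure $\nu$. Let $Q_z(h)$ be the squared $H^1(g_z)$ norm of the $g_z$-transverse traceless part of $u_z^{4/(n-2)}h$. Fix $z$ and write $y=\Xi_x(z)=u^{4/(n-2)}x$. We will show that
\begin{equation}\label{eq:transport}
\limsup\frac{\fd(y)^2}{\eps^2}\le C\Big(\int u_z^2\,d\nu+Q_z(h)\Big),
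\end{equation}
with $C$ independent of $z$. The implied constants in $O(\cdot)$ may depend on $z$.

\emph{Step 1: a linear bound.}
Choose $z'$ near $z$ which minimizes $\|u-\tilde u_{z'}\|$. Then $z'\to z$, and $v=u-\tilde u_{z'}$ tends to zero uniformly. We claim that
$$
\vartheta:=\|v\|+\|R_y-\kappa\|=O(\eps).
$$
By \eqref{eq:approx},
$$
L_xv=(R_y/\kappa-1)u^q+u^q-\tilde u_{z'}^q+O(\eps)\quad\text{in }L^2.
$$
If $\vartheta/\eps\to\infty$, then $v/\vartheta$ and $(R_y/\kappa-1)/\vartheta$ have limits $v_\infty$ and $\eta$, not both zero, with
$$
(L_0-qu_z^{q-1})v_\infty=\eta u_z^q.
$$
Since $y$ is balanced, $\eta$ is a first harmonic of $g_z$. The kernel of the operator on the left consists of $u_z$ times such harmonics. It is spanned by the $z$-derivatives of $u_z$. Pairing with $\eta u_z$ gives $\eta=0$. So $v_\infty$ lies in the kernel. It is orthogonal to the kernel by the choice of $z'$, a contradiction.

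In Steps 2 and 3 we write $z$ for $z'$. This does not affect any limit.

\emph{Step 2: the gradient of $u$.}
Now $(u-\chi u_z)/\eps$ is bounded in $H^1$; call its limit $v_\infty$. Choose smooth functions $\bar v\to v_\infty$ in $H^1$ with slowly growing $C^2$ norms, and put
$$
\psi=u-\chi(u_z+\eps\bar v),\qquad w=du-\chi\,d(u_z+\eps\bar v)=d\psi+(u_z+\eps\bar v)\,d\chi.
$$
Then $\psi/\eps$ is bounded in $H^1$ and has limit zero. The function $\Delta_xu-\chi\Delta_{g_0}u_z$ is $O(\eps)$ in $L^2$, while $k/\eps$ and $d\bar v$ converge strongly in $L^2$. Integration by parts and \eqref{eq:bad} therefore give $\int\langle w,d\psi\rangle=o(\eps^2)$. Hence
\begin{equation}\label{eq:w}
\|w\|\le\|u_z\,d\chi\|+o(\eps).
\end{equation}

\emph{Step 3: a chart for $y$.}
Put $t=u/u_z-1$ on $\spt\chi$. There
$$
dt=\eps\,d(v_\infty/u_z)+w/u_z+o(\eps)\quad\text{in }L^2.
$$
Apply the recipe \eqref{eq:recipe} to the metrics $y$ and $g_z$, with $\xi=1-\chi\beta(Ct^2)$ for a large dimensional constant $C$. This gives a chart $(\chi_y,k_y)$ of $y$ in the round sphere $(S^n,g_z)$ satisfying \ref{G1} and \ref{G2}. Its limit tensor is
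$$
h_y=u_z^{4/(n-2)}\Big(h+\frac4{n-2}\frac{v_\infty}{u_z}g_0\Big).
$$
The cutoffs vary only on sets of vanishing volume, and the zeroth-order terms converge strongly. So only $\nabla k-\eps\nabla h$, $d\chi$ and $w/u_z$ contribute to the next estimate. Passing from $g_0$ to $g_z$ weights Dirichlet integrals by $u_z^2$. By \eqref{eq:w},
$$
\limsup\eps^{-2}\big(\|k_y-\eps h_y\|^2_{H^1(g_z)}+\|d\chi_y\|^2_{L^2(g_z)}\big)\le C\int u_z^2\,d\nu.
$$
Lemma \ref{lem:limit} gives $R_y-\kappa=o(\eps)$ and replaces $h_y$ by its transverse traceless part. This proves \eqref{eq:transport}.

\emph{Step 4: averaging.}
Let $\Lambda(z)$ be the right side of \eqref{eq:transport} plus $\int u_z\,d\varpi$. By \eqref{eq:b} it has the first required property. For $z\in\partial B_D$,
$$
\int_{S^n}u_z^2\le Ce^{-D},\qquad\int_{S^n}|du_z|^2+u_z^p\le C.
$$
By rotational symmetry the same bounds hold for the means over $z\in\partial B_D$ at a fixed point of $S^n$. This handles the terms with $\nu$ and $\varpi$. For any tensor $h'$,
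\begin{equation}\label{eq:Qz}
Q_z(h')\le C\int u_z^2|\nabla h'|^2+(|du_z|^2+u_z^p)|h'|^2.
\end{equation}
Let $h_\rho$ be a mollification of $h$ at scale $\rho$. By \eqref{eq:Qz}, the mean of $Q_z(h-h_\rho)$ is at most $C(e^{-D}+\rho^2)$.

The form $Q_z$ is unchanged by adding Lie derivatives of $g_0$. So in $Q_z(h_\rho)$ we may replace $h_\rho$ by a tensor of $C^1$ norm $C\rho^{-n}$ which vanishes at the maximum point $\xi$ of $u_z$. Since $(|du_z|^2+u_z^p)\dist(\xi,\cdot)^2\le Cu_z^2$, we get $Q_z(h_\rho)\le C\rho^{-2n}e^{-D}$. Take $\rho^2=e^{-D/(n+1)}$.
\end{proof}

\subsection{The linear estimate}
Put $\phi=\eps^{1/(4n)}$ on $X$. Then $\phi\le C\delta^{1/(8n)}$. In the collar, with constants depending on $(M,g)$,
\begin{equation}\label{eq:weight}
cr^{1/16}\le\phi\le Cr^{1/(16n)}.
\end{equation}
Let $A_g$ be the Schouten tensor of $g$. The metric $r^{-2}(dr^2+g-r^2A_g)$ satisfies the Einstein equation up to an error of norm $O(r^3)$ \cite{FG12}. Let $g_1$ equal this metric for $r\le r_1/2$ and equal $g_X$ outside $\{r<r_1\}$, with a cutoff in between.

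For symmetric two-tensors $h$ on $X$ define
$$
\|h\|_{l,\phi}=\sup_{x\in X}\phi(x)^{-1}\|\Xi_x^*h\|_{C^{l,1/2}(B_1)}.
$$
By \eqref{eq:weight}, $r^{1/8}=o(\phi)$ as $r\to0$. So for $r_1$ small enough, \eqref{eq:pinch} and Proposition \ref{prop:collar} give
\begin{equation}\label{eq:error}
\|g_1-g_X\|_{4,\phi}+\|\Ric_{g_1}+ng_1\|_{0,\phi}\le C,
\end{equation}
with $C$ depending only on $n$.

Let $\mathcal P=\Delta_L+2n$, where $\Delta_L$ is the Lichnerowicz Laplacian of $g_1$. We use the following result of Lee \cite[Theorem C and Proposition D]{Lee06}. On an asymptotically hyperbolic $(n+1)$-manifold where $\mathcal P$ has no $L^2$ kernel,
\begin{equation}\label{eq:lee}
\mathcal P:r^sC^{2,1/2}\to r^sC^{0,1/2}\quad\text{is an isomorphism for }0<s<n.
\end{equation}
In curvature $-1$, $\mathcal P$ is $\nabla^*\nabla+2n$ on pure trace tensors and $\nabla^*\nabla-2$ on traceless ones. For the latter, Koiso's identity \cite[Chapter 12]{Bes87} gives $\int|\nabla h|^2\ge(n+1)\int|h|^2$. The resulting positivity persists when the curvature is close to $-1$. So \eqref{eq:lee} holds on $\Hy$ and on $(X,g_1)$.

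\begin{proposition}\label{prop:inverse}
If $\delta$ is small, then for each $f$ with $\|f\|_{0,\phi}<\infty$ the equation $\mathcal Ph=f$ has a unique solution with $\|h\|_{2,\phi}<\infty$. It satisfies $\|h\|_{2,\phi}\le C\|f\|_{0,\phi}$, with $C=C(n)$.
\end{proposition}
\begin{proof}
We first prove the estimate for all $h$ of finite norm. If it fails, there is a sequence with $\delta\to0$, $\|h\|_{2,\phi}=1$ and $\|\mathcal Ph\|_{0,\phi}\to0$. Choose $x$ at which at least half of the first norm is attained. By Proposition \ref{prop:decay}, the tensors $\phi(x)^{-1}\Xi_x^*h$ converge locally to a solution of $\mathcal Ph_\infty=0$ on $\Hy$, with $|h_\infty|\le C\Lambda^{1/(8n)}$. The interior Schauder estimate shows that $h_\infty\ne0$.

By Jensen's inequality, the spherical means of $|h_\infty|$ decay exponentially. Average the rotations of $h_\infty$ against a character of $SO(n+1)$. The result is again a solution. It is bounded pointwise by a multiple of the spherical mean, so it vanishes by \eqref{eq:lee}. The Peter--Weyl theorem now gives $h_\infty=0$, a contradiction.

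For compactly supported $f$, \eqref{eq:lee} with $s=1$ provides a solution, and it has finite norm by \eqref{eq:weight}. For general $f$, use cutoffs, the estimate and local compactness.
\end{proof}

\subsection{The nonlinear equation}
\begin{proof}[Proof of Theorem \ref{thm:main}]
First let $M$ be oriented. Let $\mathsf b_g=\delta_g+\frac12d\tr_g$ be the Bianchi operator. Following \cite{Biq00}, consider
$$
\Ric_{g_1+h}+n(g_1+h)+\delta^*_{g_1+h}\mathsf b_{g_1}h=0.
$$
This equation has the form
\begin{equation}\label{eq:einstein}
\tfrac12\mathcal Ph=-(\Ric_{g_1}+ng_1)+\mathcal Q(h),
\end{equation}
where $\mathcal Q$ vanishes to second order in the two-jet of $h$. On a ball $\|h\|_{2,\phi}\le C'$, the map $\mathcal Q$ has Lipschitz constant at most $CC'\sup\phi$ in the weighted norms. For small $\delta$, Proposition \ref{prop:inverse}, \eqref{eq:error} and the contraction principle give a solution with $\|h\|_{2,\phi}\le C$. It is smooth in $X$. By \eqref{eq:pinch} and \eqref{eq:error}, the metric $g_+=g_1+h$ satisfies $|\sec+1|\le C\delta^{1/(8n)}$.

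The Bianchi identity for $g_+$ shows that the one-form $\mathsf b_{g_1}h$ is annihilated by $\nabla^*\nabla-\Ric_{g_+}$. It tends to zero at infinity by \eqref{eq:weight}, and $\Ric_{g_+}<0$. By the maximum principle it vanishes. Hence $\Ric_{g_+}=-ng_+$.

We know that $h\in r^sC^{2,1/2}$ for some $s>0$. The right side of \eqref{eq:einstein} is then $O(r^3+r^{2s})$. Repeated use of \eqref{eq:lee} gives $h\in r^{5/2}C^{2,1/2}$, since $5/2<n$. So $r^2g_+$ extends to a $C^2$ metric on $\overline X$ which induces $g$. Proposition \ref{prop:handles} supplies the handles.

Finally let $M$ be nonorientable. By Aubin's covering lemma \cite{Aub76}, the Yamabe constant of its orientation cover is at least $Y(M,[g])$. Carry out the construction on the cover, with $\rho^2$ invariant. The deck involution acts on $\overline X$ and preserves $g_1$, $b$ and $\fd$. It preserves $g_+$, because the iteration solving \eqref{eq:einstein} is equivariant. A fixed point in $X$ would be an invariant metric, and its quotient would give
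$$
Y(M,[g])\le2^{-2/n}Y_n+o(1),
$$
which is false for small $\delta$. So the action is free, and the quotient is a filling of $(M,[g])$. The Morse argument of Proposition \ref{prop:handles} applies on the quotient.
\end{proof}

\appendix
\section{Manifolds satisfying the hypothesis}\label{app:examples}

By Kobayashi \cite{Kob87}, every connected sum of copies of $S^1\times S^{n-1}$ has conformal classes with Yamabe constant arbitrarily close to $Y_n$. The following standard concentration argument shows that groups other than free groups occur in Corollary \ref{cor:top}.

\begin{proposition}
Let $2\le l<n/2$, and let $\Sigma_j$ be closed hyperbolic $l$-manifolds whose injectivity radii tend to infinity. Then the Yamabe constants $Y^{(j)}$ of the products $\Sigma_j\times S^{n-l}$ tend to $Y_n$.
\end{proposition}
\begin{proof}
The products have the same constant scalar curvature $R>0$. Let $u_j$ be Yamabe minimizers with $\|u_j\|_{L^p}=1$, so that $\kappa Lu_j=Y^{(j)}u_j^q$. At a maximum point, $Y^{(j)}u_j^{q-1}\ge R$. Take a pointed limit there, rescaling if the maxima are unbounded. We obtain a nonzero solution $u$ of finite energy, with $\|u\|_{L^p}\le1$, on $\R^n$ or on the product of hyperbolic $l$-space with $S^{n-l}$. Both spaces are conformal to open subsets of $S^n$. Testing the equation with $u$ gives
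$$
Y_n\|u\|_{L^p}^2\le(\lim Y^{(j)})\|u\|_{L^p}^p,
$$
and the claim follows.
\end{proof}

\begin{thebibliography}{MWYZ26}
\bibitem[Aub76]{Aub76} T. Aubin, \emph{\'Equations diff\'erentielles non lin\'eaires et probl\`eme de Yamabe concernant la courbure scalaire}, J. Math. Pures Appl. \textbf{55} (1976).
\bibitem[Bes87]{Bes87} A. Besse, \emph{Einstein manifolds}, Springer, 1987.
\bibitem[Bi26]{Bi26} Y. Bi, \emph{A note on the cube inequality}, arXiv:2610.28390.
\bibitem[Biq00]{Biq00} O. Biquard, \emph{M\'etriques d'Einstein asymptotiquement sym\'etriques}, Ast\'erisque \textbf{265} (2000).
\bibitem[BZ26]{BZ26} Y. Bi and J. Zhu, \emph{Positive scalar curvature obstructions via singular dimension descent}, arXiv:2606.20528.
\bibitem[CGQ20]{CGQ20} S.-Y. A. Chang, Y. Ge and J. Qing, \emph{Compactness of conformally compact Einstein 4-manifolds II}, Adv. Math. \textbf{373} (2020).
\bibitem[CZ24]{CZ24} S. Cecchini and R. Zeidler, \emph{Scalar and mean curvature comparison via the Dirac operator}, Geom. Topol. \textbf{28} (2024).
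\bibitem[Don83]{Don83} S. Donaldson, \emph{An application of gauge theory to four-dimensional topology}, J. Differential Geom. \textbf{18} (1983).
\bibitem[DS25]{DS25} C. Dong and A. Song, \emph{Stability of Euclidean 3-space for the positive mass theorem}, Invent. Math. \textbf{239} (2025).
\bibitem[FG12]{FG12} C. Fefferman and C. R. Graham, \emph{The ambient metric}, Princeton University Press, 2012.
\bibitem[GH17]{GH17} M. Gursky and Q. Han, \emph{Non-existence of Poincar\'e--Einstein manifolds with prescribed conformal infinity}, Geom. Funct. Anal. \textbf{27} (2017).
\bibitem[GL91]{GL91} C. R. Graham and J. M. Lee, \emph{Einstein metrics with prescribed conformal infinity on the ball}, Adv. Math. \textbf{87} (1991).
\bibitem[Hit90]{Hit90} N. Hitchin, \emph{The geometry and topology of moduli spaces}, in Lecture Notes in Math. \textbf{1451}, Springer, 1990.
\bibitem[HJ22]{HJ22} U. Hamenst\"adt and F. J\"ackel, \emph{Stability of Einstein metrics and effective hyperbolization in large Hempel distance}, preprint, 2022.
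\bibitem[Jia26]{Jia26} R. Jia, \emph{The Schoen--Yau--Schick obstruction in all dimensions}, arXiv:2611.24429.
\bibitem[Kob87]{Kob87} O. Kobayashi, \emph{Scalar curvature of a metric with unit volume}, Math. Ann. \textbf{279} (1987).
\bibitem[Lee06]{Lee06} J. M. Lee, \emph{Fredholm operators and Einstein metrics on conformally compact manifolds}, Mem. Amer. Math. Soc. \textbf{183} (2006).
\bibitem[Lor26]{Lor26} J. Loren, \emph{Sharp Yamabe bounds for spherical three-space forms via four-dimensional Poincar\'e--Einstein compactness}, arXiv:2610.18793.
\bibitem[LQS17]{LQS17} G. Li, J. Qing and Y. Shi, \emph{Gap phenomena and curvature estimates for conformally compact Einstein manifolds}, Trans. Amer. Math. Soc. \textbf{369} (2017).
\bibitem[MWYZ26]{MWYZ26} L. Mazurowski, T. Wang, X. Yao and X. Zhou, \emph{A Poincar\'e--Einstein Liouville theorem and the Yamabe invariant of lens spaces}, arXiv:2611.08957.
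\bibitem[MY24]{MY24} L. Mazurowski and X. Yao, \emph{On the stability of the Yamabe invariant of $S^3$}, arXiv:2402.00815.
\bibitem[OAI26]{OAI26} OpenAI, \emph{Positive scalar curvature and uniform codimension-two width}, preprint, 2026, github.com/openai/math.
\bibitem[SY81]{SY81} R. Schoen and S.-T. Yau, \emph{Proof of the positive mass theorem II}, Comm. Math. Phys. \textbf{79} (1981).
\bibitem[SY88]{SY88} R. Schoen and S.-T. Yau, \emph{Conformally flat manifolds, Kleinian groups and scalar curvature}, Invent. Math. \textbf{92} (1988).
\bibitem[WWXZ26]{WWXZ26} G. Wang, J. Wang, Z. Xie and B. Zhu, \emph{Scalar-mean rigidity theorem and Llarull's theorem for nonspin manifolds}, arXiv:2609.15907.
\end{thebibliography}

\end{document}
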